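# A spectral theorem for reduced Floer theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe how symplectic cohomology is distributed over the level sets of any Hamiltonian, or any family of commuting Hamiltonians, on a closed symplectic manifold. Each local factor of quantum cohomology lives on a compact connected set of levels, its spectrum, and the Entov–Polterovich partial quasi-state is the maximum over this spectrum. We also show that reduced symplectic cohomology is dual to the quantum cohomology ideal-valued quasi-measure. Three consequences follow on every closed symplectic manifold. Heavy sets are SH-heavy, as conjectured by Dickstein–Ganor–Polterovich–Zapolsky. SH-full sets are superheavy, which was left open by Mak–Sun–Varolgunes. All Entov–Polterovich partial quasi-states are simple.

**Contents.** 1. Introduction. 2. Floer theory. 3. Commuting Hamiltonians. 4. Proof of Theorem 1. 5. Duality.

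## 1 Introduction

Floer theory measures a compact subset $K$ of a symplectic manifold in two ways. Entov–Polterovich homogenized spectral invariants to obtain partial quasi-states, and used these to define heavy and superheavy sets [8, 9]. Groman, Varolgunes and Venkatesh completed Floer complexes with respect to action, and obtained a symplectic cohomology $SH^*(K)$ supported on $K$ [11, 20, 21].

Venkatesh computed a reduced version $\overline{SH^*}$ of the second invariant for the disk bundles $D_R$ in a negative line bundle $E$ with negativity constant $k$ [21]. Her result reads
$$\overline{SH^*}(D_R)\simeq\bigoplus_{ev(\lambda)\le k\pi R^2}QH^*_\lambda(E).\tag{1}$$
The summands are the generalized eigenspaces of quantum multiplication by the first Chern class of the bundle, and $ev$ is the Novikov valuation. Formula (1) resembles a spectral theorem for the Hamiltonian $k\pi r^2$: each summand sits at a definite energy, and a sublevel set collects the summands below it. Related computations in closed manifolds appear in [5, 13]. All of them concern very symmetric domains. We prove a spectral theorem that requires no symmetry, and we use it to identify the two ways of measuring $K$.

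Let $(M,\omega)$ be a closed connected symplectic manifold. Let $Q=QH^*(M;\Lambda)$ be its quantum cohomology over the Novikov field, with ground field of characteristic zero. The primitive idempotents $e_1,\dots,e_\ell$ split $Q$ into local algebras $e_iQ$. Every non-zero idempotent $e$ defines a partial quasi-state $\zeta_e:C(M)\to\mathbb R$. A compact set $K$ is *$e$-heavy* if $\zeta_e(H)\ge\min_KH$ for all $H$, and *$e$-superheavy* if $\zeta_e(H)\le\max_KH$ for all $H$. We omit $e$ when $e=1$. Mak–Sun–Varolgunes proved that $K$ is $e$-heavy exactly when $e$ has non-zero image in $SH^*(K)$ [16].

Following Cardin–Viterbo [3], we say that $F,G\in C(M)$ *commute* if they are uniform limits of smooth functions $F_n,G_n$ with $\{F_n,G_n\}\to0$ uniformly. A continuous map $\Phi:M\to B$ to a compact metrizable space is *involutive* if any two continuous functions pulled back from $B$ commute. Integrable systems are involutive, and so is any single continuous function. The *$e$-spectrum* of $\Phi$ is
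$$\Sigma_e(\Phi)=\{b\in B\mid \Phi^{-1}(b)\text{ is }e\text{-heavy}\}.$$
Equivalently, it is the set of fibers whose symplectic cohomology detects $e$. Our main result is the following.

**Theorem 1.** *Let $\Phi:M\to B$ be involutive and let $e$ be a non-zero idempotent. The spectrum $\Sigma_e(\Phi)$ is compact and non-empty, and*
$$\zeta_e(f\circ\Phi)=\max_{\Sigma_e(\Phi)}f\qquad\text{for every }f\in C(B).\tag{2}$$
*For closed $P\subset B$, the set $\Phi^{-1}(P)$ is $e$-heavy if and only if $P$ meets $\Sigma_e(\Phi)$, and $e$-superheavy if and only if $P$ contains $\Sigma_e(\Phi)$. If $e$ is primitive, then $\Sigma_e(\Phi)$ is connected.*

In particular, $\zeta_e(\max(F,G))=\max(\zeta_e(F),\zeta_e(G))$ whenever $F$ and $G$ commute.

**Remark 1)** The closest earlier result is in [16]. It is shown there that a smooth involutive map has a heavy fiber. When $eQ$ is a field, this fiber is superheavy and (2) follows. In general the inequality $\ge$ in (2) is the definition of heaviness, and the opposite inequality is the new content. Max formulas and inequalities for disjointly supported Hamiltonians were proved in [2, 12, 18]. Those results concern spectral invariants before homogenization, and they impose geometric conditions on the supports.

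Our second result identifies the dual of the reduced theory. Dickstein–Ganor–Polterovich–Zapolsky [6] attach to a compact set the ideal
$$\tau(K)=\bigcap_{U\supset K\text{ open}}\ker\big(Q\to SH^*(M\setminus U)\big).$$
They call $K$ *SH-heavy* if $\tau(K)\ne0$. The condition $\tau(K)=Q$ says that $K$ is *SH-full* in the sense of Tonkonog–Varolgunes [19]. The reduced symplectic cohomology of a compact set is always a quotient of $Q$ (Lemma 1).

**Theorem 2.** *Let $K\subset M$ be compact. For every sufficiently small compact neighborhood $K'$ of $K$, the Poincaré pairing on $Q$ induces a perfect pairing*
$$\tau(K)\otimes\overline{SH^*}(K')\longrightarrow\Lambda.$$

These results and their proofs give a complete dictionary between the two theories. Write $c(e;H)$ for the spectral invariant of $e$.

**Theorem 3.** *Let $K\subset M$ be compact and let $e$ be a non-zero idempotent.*

*(a) The following are equivalent.*

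1. *$K$ is $e$-heavy.*
2. *$e\cdot\tau(K)\ne0$.*
3. *Every neighborhood of $K$ supports a function $H$ with $\zeta_e(H)>0$.*
4. *For every neighborhood of $K$, the invariant $c(e;\cdot)$ is unbounded on the Hamiltonians supported there.*

*(b) The following are equivalent.*

1. *$K$ is $e$-superheavy.*
2. *$K$ meets every $e$-heavy set.*
3. *$e\in\tau(K)$.*

*(c) For every $H\in C(M)$,*
$$\zeta_e(H)=\max_{X\ e\text{-heavy}}\ \min_XH=\min_{X\ e\text{-superheavy}}\ \max_XH.$$

**Remark 2)** For $e=1$, the equivalence of (a1) and (a2) is Conjecture 1.52 of [6]. The implication from (a2) to (a1) is proved in [16]. The converse was known for certain index-bounded domains in aspherical manifolds [6]; see also [17].

**Remark 3)** Part (b) says that SH-full sets are superheavy. This is proved in [16, Theorem 1.13] when $c_1$ vanishes on $\pi_2(M)$ and certain boundary depths are finite. It is suggested there that SH-fullness might be the weaker condition in general.

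**Remark 4)** Condition (a3) is the *pseudoheaviness* of Kawasaki–Orita. By [14, Proposition 4.7], its equivalence with (a1) implies that $\zeta_e$ is *simple*: the associated set function takes only the values $0$ and $1$. This was known for the genuine quasi-states defined by field factors of $Q$ [16]; see the discussion in [4].

We can now state the analogue of (1) for an arbitrary $H\in C(M)$. Define the *bands* of $H$ to be the intervals
$$\mathcal B_i=[-\zeta_{e_i}(-H),\ \zeta_{e_i}(H)],\qquad i=1,\dots,\ell.$$
For $s\le s'$, let $M_{s,s'}=H^{-1}([s,s'])$. Denote by $\widehat{SH^*}$ the completed theory of [21], which is the Hausdorff quotient of $SH^*$.

**Theorem 4.** *(a) $SH^*(M_{s,s'})\neq0$ if and only if $[s,s']$ meets a band. The same holds for $\overline{SH^*}$ and $\widehat{SH^*}$.*

*(b) If neither $s$ nor $s'$ lies in a band, there are isomorphisms of $\Lambda$-algebras*
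$$SH^*(M_{s,s'})\simeq\widehat{SH^*}(M_{s,s'})\simeq\overline{SH^*}(M_{s,s'})\simeq\bigoplus_{\mathcal B_i\subset[s,s']}e_iQ.$$

*(c) If $[s,s']$ lies in the interior of a band, then $\overline{SH^*}(M_{s,s'})$ is a proper subspace of $\widehat{SH^*}(M_{s,s'})$.*

**Remark 5)** The bands replace the numbers $ev(\lambda)$ in (1). Since our manifolds are closed, Theorem 4 is a counterpart of the disk and annulus computations of [21] and does not contain them. Section 2.3 of [21] asks when the reduced and completed theories agree. Parts (b) and (c) answer this for shells whose ends lie in gaps and for shells inside a band.

Theorem 1 rests on one observation. Floer classes for commuting functions $F$ and $G$ can be glued to a class for $\min(F,G)$ once they agree for $\max(F,G)$. If both classes represent $e$, the obstruction is a torsion element, killed by some power $T^C$ of the Novikov variable. Squaring the two classes doubles the Hamiltonians, but the same $T^C$ kills the new obstruction. The cost of gluing therefore disappears under homogenization.

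### 1.1 Outline of paper

Section 2 lists the published results that we use and expresses the reduced theory through spectral invariants. Section 3 proves the gluing statement, and Section 4 proves Theorem 1. Section 5 develops duality and proves Theorems 2, 3 and 4.

## 2 Floer theory

We use the cohomological conventions of [16, 20], with contractible orbits only. For general $M$ the constructions quoted in this section involve virtual counts. Our arguments use them only through the properties stated here.

Fix a field $\Bbbk$ of characteristic zero, and let
$$\Lambda=\Big\{\sum_{i\ge0}c_iT^{\alpha_i}\ \Big|\ c_i\in\Bbbk,\ \mathbb R\ni\alpha_i\to\infty\Big\}.$$
This field is complete for the valuation $ev$ given by the lowest exponent. Let $\Lambda_0=\{ev\ge0\}$.

The algebra $Q$ is finite-dimensional, $\mathbb Z/2$-graded and graded commutative. Its idempotents are even, hence central. The Poincaré pairing $\langle a,b\rangle=\int_Mab$ is non-degenerate. We take orthogonal complements only of graded subspaces, so left and right complements agree.

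A *Hamiltonian* is a smooth function on $S^1\times M$. A *function* is an element of $C(M)$, and $\|\cdot\|$ is the uniform norm. We write $F\wedge G=\min(F,G)$ and $F\vee G=\max(F,G)$.

### 2.1 Hamiltonian Floer theory

For a non-degenerate Hamiltonian $H$, the complex $CF^*(H)$ is the free $\Lambda_0$-module on the periodic orbits of $H$. Each Floer solution is weighted by $T$ raised to its topological energy. The cohomology $HF^*(H)$ is a $\mathbb Z/2$-graded $\Lambda_0$-module with the following properties.

**(F1) Continuation** [16, 20]. For $H\le H'$ there are functorial maps $\kappa:HF^*(H)\to HF^*(H')$. The inverse of the PSS isomorphism gives maps $\pi:HF^*(H)\to Q$ with $\pi\kappa=\pi$, which induce isomorphisms $HF^*(H)\otimes\Lambda\simeq Q$. In particular, $\ker\pi$ is the torsion submodule.

**(F2) Shifts.** Adding a constant $s$ to $H$ does not change the complex. The resulting identifications $\sigma_s:HF^*(H)\to HF^*(H+s)$ commute with continuation. For $s\geq0$, the continuation map from $H$ to $H+s$ is $T^s\sigma_s$.

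**(F3) Products** [1], [19, Section 5], [10]. Let $H_0,H_1,H_2$ be non-degenerate. Suppose that $H_1,H_2<H$ and $2H<H_0$ for some smooth function $H$. Then the pair-of-pants product
$$HF^*(H_1)\otimes HF^*(H_2)\to HF^*(H_0)$$
is defined over $\Lambda_0$. It commutes with continuation in each of the three Hamiltonians, and $\pi$ takes it to the quantum product.

For this product one uses the perturbation $H\otimes\alpha$, where $\alpha$ is a closed one-form of weights $1,1,2$, and interpolates monotonically to $H_1,H_2,H_0$ along the ends. All solutions then have non-negative topological energy.

**(F4) Acyclic squares** (Varolgunes [20, Proposition 4.1.1]). Let $A_+,A_-\ge0$ be smooth functions such that $\{A_+>0\}$ and $\{A_->0\}$ are the interiors of disjoint compact smooth domains. Suppose that
$$H,\quad H+A_+,\quad H+A_-,\quad H+A_++A_-$$
are non-degenerate, and that no periodic orbit of any of them meets both $\{A_+>0\}$ and $\{A_->0\}$. Then the square of their Floer complexes has acyclic total complex. In particular,
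$$HF^*(H)\xrightarrow{(\kappa,\kappa)}HF^*(H+A_+)\oplus HF^*(H+A_-)\xrightarrow{\kappa-\kappa}HF^*(H+A_++A_-)$$
is exact.

We recall why (F4) holds. Modulo the maximal ideal of $\Lambda_0$, only solutions of zero topological energy contribute. These are the stationary cylinders over orbits along which two of the Hamiltonians agree. Each orbit avoids one of the two open sets, so the square becomes a direct sum of edges and squares of isomorphisms. Finally, a finite free complex over $\Lambda_0$ is acyclic if its reduction is.

For $H\in C(M)$, define
$$V(H)=\varinjlim_{H'<H}HF^*(H'),$$
where $H'$ runs over non-degenerate Hamiltonians. The maps $\kappa,\pi,\sigma_s$ pass to these modules, and (F1) and (F2) continue to hold. There is also a continuation map $V(H)\to HF^*(H'')$ for every non-degenerate $H''\geq H$.

Given $H_1,H_2<H$, choose a smooth function $\tilde H$ with $H_1,H_2<\tilde H<H$, and a non-degenerate $H_0$ with $2\tilde H<H_0<2H$. In this way (F3) gives a $\Lambda_0$-bilinear product
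$$V(H)\otimes V(H)\to V(2H),\qquad\kappa(xy)=\kappa(x)\kappa(y),\qquad\pi(xy)=\pi(x)\pi(y).\tag{3}$$

### 2.2 Spectral invariants

For $a\in Q$ and non-degenerate $H$, let
$$c(a;H)=\sup\{s\mid T^{-s}a\in\pi(HF^*(H))\}.$$
This is finite when $a\neq0$. It is monotone in $H$ and satisfies
$$c(\lambda a;H+s)=c(a;H)+ev(\lambda)+s.$$
It is therefore $1$-Lipschitz in $H$ and extends to continuous Hamiltonians. For $H\in C(M)$,
$$c(a;H)>0\ \Longrightarrow\ a\in\pi(V(H))\ \Longrightarrow\ c(a;H)\ge0.\tag{4}$$

We need the triangle inequality [16, Theorem 2.5] and Poincaré duality [7], [16, Lemma 2.7]. For $H\in C(M)$ and $s,s'\in\mathbb R$, they give
$$c(ab;(s+s')H)\ge c(a;sH)+c(b;s'H),\tag{5}$$
$$c(a;-H)=\inf_{b:\ \langle a,b\rangle\ne0}\big(ev\langle a,b\rangle-c(b;H)\big).\tag{6}$$
In the references, the right side of (6) is written as $-\sup c(b;H)$, taken over those $b$ for which $\langle a,b\rangle$ has a non-zero constant term. Rescaling $b$ by powers of $T$ shows that the two expressions agree.

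Let $e$ be a non-zero idempotent. By (5), the sequence $c(e;nH)$ is superadditive. The partial quasi-state is defined by
$$-\zeta_e(-H)=\lim_{n\to\infty}\frac{c(e;nH)}n=\sup_{n\geq1}\frac{c(e;nH)}n.\tag{7}$$
It is monotone, and $\zeta_e(mH+s)=m\zeta_e(H)+s$ for integers $m\ge0$ and $s\in\mathbb R$. The empty set is neither heavy nor superheavy.

### 2.3 Symplectic cohomology

Let $K\subset M$ be compact. Choose non-degenerate Hamiltonians $H_0\le H_1\le\cdots$ that are negative on $K$ and cofinal among all Hamiltonians negative on $K$. Let
$$SC^*(K)=\bigoplus_nCF^*(H_n)[\mathbf q]$$
be their mapping telescope, with differential $\partial$. It is a free $\Lambda_0$-module, and its cohomology is
$$V_K=\varinjlim_{H|_K<0}HF^*(H)=\varinjlim_{F\ge0,\ F|_K=0}V(F).\tag{8}$$
The two limits agree because a Hamiltonian $H$ that is negative on $K$ lies strictly below $F=0\vee(\max_tH_t+\epsilon)$, which vanishes on $K$ for small $\epsilon>0$.

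Let $\widehat{SC^*}(K)=\varprojlim_sSC^*(K)/T^sSC^*(K)$, with differential $\hat\partial$, and set
$$SH^*(K)=H(\widehat{SC^*}(K))\otimes\Lambda.$$
Completion induces the restriction map $r_K:Q\simeq V_K\otimes\Lambda\to SH^*(K)$. We write
$$I(K)=\ker r_K.$$
Thus $\tau(K)$ is the intersection of the spaces $I(L)$ over all compact $L$ disjoint from $K$. We quote three results.

**(SH1)** [1, 19, 20] Each $SH^*(K)$ is a unital algebra. The maps $r_K$ are unital algebra maps, compatible with restriction to smaller sets, and $r_M$ is an isomorphism. In particular, $I(K)$ is an ideal.

**(SH2)** [20] If $K\cup L=M$, there is a Mayer–Vietoris sequence
$$\cdots\to SH^*(M)\to SH^*(K)\oplus SH^*(L)\to SH^*(K\cap L)\xrightarrow{\ \delta\ }SH^{*+1}(M)\to\cdots,$$
obtained by tensoring an exact sequence over $\Lambda_0$ with $\Lambda$.

The hypothesis of [20] is satisfied here. Write $K$ and $L$ as the zero sets of smooth functions $f,g\ge0$. At every point either $df$ or $dg$ vanishes, so $\{f,g\}=0$.

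**(SH3)** [16, Theorem 1.7(A) and Remark 1.2] A compact set $K$ is $e$-heavy if and only if $e\notin I(K)$.

### 2.4 Reduced symplectic cohomology

Give $SC^*(K)\otimes\Lambda$ the non-Archimedean norm in which the generators are orthonormal. Following [21], the *reduced* and *completed* theories are
$$\overline{SH^*}(K)=\widehat{\ker\partial}\big/\,\overline{\operatorname{im}\partial},\qquad\widehat{SH^*}(K)=\ker\hat\partial\big/\,\overline{\operatorname{im}\hat\partial}.$$
Here all complexes are tensored with $\Lambda$, and $\widehat{\ker\partial}$ is the completion of $\ker\partial$. Define
$$c_K(a)=\sup\{c(a;H)\mid H\in C(M),\ H|_K\le0\},\qquad N(K)=\{a\in Q\mid c_K(a)=\infty\}.$$

**Lemma 1.** *The function $\exp(-c_K)$ is a seminorm on $Q$, and its null space $N(K)$ is a graded ideal containing $I(K)$. Moreover $\overline{SH^*}(K)=Q/N(K)$, and this space embeds in $\widehat{SH^*}(K)$ as the image of $Q$.*

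*Proof.* By (8), $\exp(-c_K)$ is the quotient seminorm on $\ker\partial/\operatorname{im}\partial=Q$. Hence $Q/N(K)$ is a dense subspace of the normed space $\overline{SH^*}(K)$. It is finite-dimensional over a complete field, so it is also closed.

The subspace $\operatorname{im}\partial$ is dense in $\operatorname{im}\hat\partial$, so the two have the same closure. Thus $\overline{SH^*}(K)\to\widehat{SH^*}(K)$ is injective. It follows that $N(K)$ is the kernel of $Q\to SH^*(K)\to\widehat{SH^*}(K)$. It is therefore graded and contains $I(K)$. It is an ideal because $c(ab;H)\ge c(a;H)+c(b;0)$ by (5). $\square$

The first part of the next lemma is also contained in [16].

**Lemma 2.** *(a) $K$ is $e$-heavy if and only if $e\notin N(K)$. If $K$ is not $e$-heavy, it has a compact neighborhood that is not $e$-heavy.*

*(b) If $e$ is primitive and $K,L$ are $e$-heavy, then $e\notin N(K)+N(L)$.*

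*Proof.* If $K$ is $e$-heavy and $H|_K\le0$, then (7) gives $c(e;H)\le-\zeta_e(-H)\le0$. Hence $e\notin N(K)$.

If $K$ is not $e$-heavy, then after adding a constant we find $H$ with $H|_K<0$ and $\zeta_e(-H)<0$. Then $c(e;nH)\to\infty$. So $e\in N(K')\subset N(K)$ for the neighborhood $K'=\{H\le0\}$. This proves (a).

In (b), part (a) shows that $eN(K)$ and $eN(L)$ are proper ideals of the local algebra $eQ$. Their sum is therefore proper. $\square$

Since $N(K)$ is an ideal, Lemma 2(a) shows that $K$ is heavy exactly when it is $e_i$-heavy for some $i$.

## 3 Commuting Hamiltonians

### 3.1 Involutive maps

Commuting pairs form a closed subset of $C(M)\times C(M)$. Constants commute with all functions. If $F$ and $G$ commute, then so do $mF+s$ and $mG+s$ for all $m,s\in\mathbb R$.

Suppose that $\Phi:M\to\mathbb R^d$ is a uniform limit of smooth maps $\Phi_n$ whose components have Poisson brackets tending uniformly to zero. By the chain rule, $f\circ\Phi$ and $g\circ\Phi$ commute for smooth $f,g$. By closedness, they commute for continuous $f,g$. Thus $\Phi$ is involutive as a map to any compact set containing its image. For $d=1$ this applies to every continuous function.

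### 3.2 A gluing lemma

We transfer (F4) to arbitrary commuting functions.

**Lemma 3.** *Let $F$ and $G$ commute. Suppose that $x\in V(F)$ and $y\in V(G)$ have the same image in $V(F\vee G)$. Then $c(\pi(x);F\wedge G)\ge0$.*

*Proof.* First let $F$ and $G$ be smooth, without assuming that they commute. Let $\epsilon>\|\{F,G\}\|$. We claim that the hypothesis on $x$ and $y$ implies
$$c(\pi(x);F\wedge G)\ge-\epsilon.\tag{9}$$

Put $\Delta=F-G$. Choose $r\in(\epsilon/2,3\epsilon/4)$ such that $\pm r$ are regular values of $\Delta$. Choose smooth functions $\beta,\gamma:\mathbb R\to\mathbb R$ such that $\beta$ vanishes on $(-\infty,r]$, is positive on $(r,\infty)$, and
$$\beta(s)>(s\vee0)-\tfrac34\epsilon,\qquad(s\wedge0)+\tfrac34\epsilon<\gamma(s)<(s\wedge0)+\epsilon.$$
Set $A_\pm=\beta(\pm\Delta)$ and $H=G+\gamma(\Delta)$. Since $G+(\Delta\wedge0)=F\wedge G$, we have
$$H<(F\wedge G)+\epsilon,\qquad H+A_+>F,\qquad H+A_->G,\qquad H+A_++A_->F\vee G.\tag{10}$$

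Each of the four Hamiltonians on the left in (10) has the form $G+\theta(\Delta)$. Along its flow, $\Delta$ therefore changes with speed $|\{F,G\}|<\epsilon$.

Now add a $C^\infty$-small generic time-dependent perturbation to $H$, leaving $A_\pm$ fixed. All four Hamiltonians become non-degenerate. The inequalities (10) and the strict bound on the speed persist. We have $\Delta>\epsilon/2$ on $\{A_+>0\}$ and $\Delta<-\epsilon/2$ on $\{A_->0\}$, so no one-periodic orbit meets both sets. Hence (F4) applies.

By (10), we can continue $x$ to $HF^*(H+A_+)$ and $y$ to $HF^*(H+A_-)$. Their images in $HF^*(H+A_++A_-)$ agree, because the maps from $V(F)$ and $V(G)$ factor through $V(F\vee G)$. By (F4), both continued classes come from one class $z\in HF^*(H)$. Then $\pi(z)=\pi(x)$, so $c(\pi(x);H)\ge0$. The first inequality in (10) gives (9).

Now let $F,G$ be continuous and commuting, and let $\epsilon>0$. Adding small constants to smooth approximations, we find smooth $F',G'$ with
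$$F\le F'\le F+\epsilon,\qquad G\le G'\le G+\epsilon,\qquad\|\{F',G'\}\|<\epsilon.$$
The images of $x$ in $V(F')$ and of $y$ in $V(G')$ agree in $V(F'\vee G')$. By (9), $c(\pi(x);F'\wedge G')\ge-\epsilon$. Thus $c(\pi(x);F\wedge G)\ge-2\epsilon$, and $\epsilon$ was arbitrary. $\square$

## 4 Proof of Theorem 1

Fix a non-zero idempotent $e$. Step I shows that $\zeta_e$ preserves maxima of commuting functions. Step II deduces formula (2) and the description of heavy and superheavy preimages. We then prove connectedness.

### 4.1 Step I

**Lemma 4.** *Let $F$ and $G$ commute, and suppose that $c(e;F)>0$ and $c(e;G)>0$. There is a constant $C$ such that*
$$c\big(e;2^j(F\wedge G)\big)\ge-C\qquad\text{for all }j\ge0.$$

*Proof.* By (4), there are $x_0\in V(F)$ and $y_0\in V(G)$ with $\pi(x_0)=\pi(y_0)=e$. Using (3), define
$$x_{j+1}=x_jx_j\in V(2^{j+1}F),\qquad y_{j+1}=y_jy_j\in V(2^{j+1}G).$$
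Since $e$ is idempotent, $\pi(x_j)=\pi(y_j)=e$ for all $j$.

Let $\bar x_j,\bar y_j$ be the images of $x_j,y_j$ in $V(2^j(F\vee G))$, and let $d_j=\bar x_j-\bar y_j$. As $\pi(d_0)=0$, there is $C\geq0$ with $T^Cd_0=0$. The product commutes with continuation, so
$$d_{j+1}=\bar x_j\bar x_j-\bar y_j\bar y_j=\bar x_jd_j+d_j\bar y_j.$$
By induction, $T^Cd_j=0$ for every $j$, with the same $C$.

Lemma 3 now applies to $T^Cx_j$ and $T^Cy_j$. It gives $c(T^Ce;2^j(F\wedge G))\ge0$. $\square$

**Proposition 1.** *If $F$ and $G$ commute, then $\zeta_e(F\vee G)=\zeta_e(F)\vee\zeta_e(G)$.*

*Proof.* Monotonicity gives $\ge$. Let $s>\zeta_e(F)\vee\zeta_e(G)$. By (7), there is an integer $m\geq1$ for which $c(e;m(s-F))$ and $c(e;m(s-G))$ are both positive. Lemma 4 gives
$$c\big(e;2^jm\,(s-(F\vee G))\big)\ge-C.$$
Dividing by $2^jm$ and letting $j\to\infty$ yields $s-\zeta_e(F\vee G)\ge0$. $\square$

### 4.2 Step II

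Let $\Phi:M\to B$ be involutive. Write $\eta(f)=\zeta_e(f\circ\Phi)$ for $f\in C(B)$, and consider the closed set
$$\Sigma=\{b\in B\mid f(b)\le\eta(f)\text{ for all }f\in C(B)\}.$$
The next lemma is the standard representation of a max-preserving functional from idempotent analysis [15].

**Lemma 5.** *The set $\Sigma$ is non-empty, and $\eta(f)=\max_\Sigma f$ for all $f\in C(B)$.*

*Proof.* Let $s$ be any number with $f<s$ on $\Sigma$. We show that $\eta(f)\le s$.

For each $b$ in the compact set $\{f\ge s\}$ there is $g_b\in C(B)$ with $g_b(b)>\eta(g_b)$. Subtracting a constant, we may assume $\eta(g_b)=0$. Finitely many of the open sets $\{g_b>0\}$ cover $\{f\ge s\}$. Let $g$ be the maximum of these finitely many functions and of $0$. By Proposition 1, $\eta(g)=0$.

For a large integer $m$ we have $f\le s+mg$ on $B$, so $\eta(f)\le s$. If $\Sigma$ were empty, this would hold for every $s$, which is impossible. Hence $\eta(f)\le\max_\Sigma f$. The reverse inequality is the definition of $\Sigma$. $\square$

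**Lemma 6.** *Let $P\subset B$ be closed. Then $\Phi^{-1}(P)$ is $e$-heavy if and only if $P\cap\Sigma\ne\emptyset$, and $e$-superheavy if and only if $\Sigma\subset P$. In particular, $\Sigma=\Sigma_e(\Phi)$.*

*Proof.* Let $b\in P\cap\Sigma$, and suppose that $H>s$ on $\Phi^{-1}(P)$. The compact set $\Phi(\{H\le s\})$ misses $b$. Choose $f\le s$ such that $f(b)=s$ and $f\le\min_MH$ on that compact set. Then $f\circ\Phi\le H$, so $\zeta_e(H)\ge\eta(f)\ge s$. Thus $\Phi^{-1}(P)$ is $e$-heavy. If instead $P\cap\Sigma=\emptyset$, a function equal to $1$ on $P$ and $0$ on $\Sigma$ shows, by Lemma 5, that $\Phi^{-1}(P)$ is not $e$-heavy.

Let $\Sigma\subset P$, and suppose that $H<s$ on $\Phi^{-1}(P)$. The compact set $\Phi(\{H\ge s\})$ misses $P$. Choose $f\ge s$ such that $f=s$ on $P$ and $f\ge\max_MH$ on that compact set. Then $H\le f\circ\Phi$, so $\zeta_e(H)\le\eta(f)=s$. Thus $\Phi^{-1}(P)$ is $e$-superheavy. If instead $b\in\Sigma\setminus P$, a function equal to $0$ on $P$ and $1$ at $b$ shows that $\Phi^{-1}(P)$ is not $e$-superheavy. $\square$

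### 4.3 Finishing the proof

*Proof of Theorem 1.* After Lemmas 5 and 6, only connectedness remains. Let $e$ be primitive, and suppose that $\Sigma$ is the disjoint union of non-empty closed sets $\Sigma'$ and $\Sigma''$. Choose a closed neighborhood $P$ of $\Sigma'$ that misses $\Sigma''$. Put
$$K=\Phi^{-1}(P),\qquad L=\Phi^{-1}\big(\overline{B\setminus P}\big).$$
These sets cover $M$. By Lemma 6, both are $e$-heavy, while $K\cap L=\Phi^{-1}(\partial P)$ is not.

By (SH3), $r_{K\cap L}(e)=0$. Applying (SH2) to the pair $(r_K(e),0)$ gives $a\in Q$ with $r_K(a)=r_K(e)$ and $r_L(a)=0$. Therefore
$$e=(e-a)+a\in I(K)+I(L)\subset N(K)+N(L).$$
This contradicts Lemma 2(b). $\square$

**Corollary 1.** *An involutive map has either at most $\ell$ heavy fibers or uncountably many. In the first case, each heavy fiber is $e_i$-superheavy for some $i$.*

*Proof.* The set $\Sigma_1(\Phi)$ is the union of the connected sets $\Sigma_{e_i}(\Phi)$. Each of these is a point or is uncountable. If it is a point, the fiber over it is $e_i$-superheavy by Theorem 1. $\square$

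## 5 Duality

For a compact set $K$, define
$$D(K)=\big\{a\in Q\ \big|\ c(a;H)\text{ is bounded below on }\{H\in C(M):H|_K\ge0\}\big\}.$$
This set increases with $K$. The following proposition compares it with both the reduced and the unreduced theory.

**Proposition 2.** *Let $K,L\subset M$ be compact.*

*(a) $D(K)=N(K)^\perp$.*

*(b) If $K\cup L=M$, then $I(L)\subset D(K)$.*

*(c) If $K\cap L=\emptyset$, then $D(K)\subset I(L)$.*

Part (a) is in the spirit of the description of symplectic homology by bounded functionals in [21, Section 5.1], and of the use of Poincaré duality in [16]. Parts (b) and (c) carry the new information.

### 5.1 Proof of Proposition 2

For part (c), we must lift a class compatibly through an infinite tower of Floer groups. The Mittag-Leffler condition need not hold over $\Lambda_0$, but it holds up to arbitrarily small powers of $T$. This is enough.

**Lemma 7.** *Let $G_0\ge G_1\ge\cdots$ be non-degenerate Hamiltonians, and suppose that $a\in\pi(HF^*(G_n))$ for every $n$. Then there are $x_n\in HF^*(G_n)$ with $\kappa(x_{n+1})=x_n$ and $\pi(x_n)=Ta$.*

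*Proof.* A *lattice* in a finite-dimensional $\Lambda$-vector space is a finitely generated spanning $\Lambda_0$-submodule. Lattices are free, since $\Lambda_0$ is a valuation ring. For lattices $\mathcal R\subset\mathcal P$, let $[\mathcal P:\mathcal R]\geq0$ be the valuation of the determinant of the inclusion. This index is additive in towers, and Cramer's rule gives $T^{[\mathcal P:\mathcal R]}\mathcal P\subset\mathcal R$.

Let $Z_n=\ker\pi\subset HF^*(G_n)$. By Smith normal form, $Z_n$ is a finite sum of modules $\Lambda_0/T^\alpha\Lambda_0$. Fix $n$ and write $Z_n=\mathcal P/\mathcal R$ as a quotient of lattices. For $m\ge n$, the image of $Z_m$ in $Z_n$ is $\mathcal P_m/\mathcal R$, where the $\mathcal P_m$ form a decreasing sequence of lattices.

The numbers $[\mathcal P_m:\mathcal R]$ decrease, so they converge. Given $\epsilon>0$, there is therefore $m>n$ such that $T^\epsilon\mathcal P_m\subset\mathcal P_{m'}$ for all $m'\ge m$.

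Passing to a subsequence does not change the inverse limit of the tower. We may thus assume that the modules $E_n=\kappa(Z_{n+1})\subset Z_n$ satisfy
$$T^{2^{-n-1}}E_n\subset\kappa(E_{n+1}).\tag{11}$$

For each $n$, choose a lift of $a$ to $HF^*(G_{n+1})$, and let $u_n$ be its image in $HF^*(G_n)$. Then $u_n-\kappa(u_{n+1})\in E_n$. We construct $v_n\in T^{2^{-n}}E_n$ inductively, starting with $v_0=0$. The element
$$v_n+T\big(u_n-\kappa(u_{n+1})\big)$$
lies in $T^{2^{-n}}E_n$. By (11), it equals $\kappa(v_{n+1})$ for some $v_{n+1}\in T^{2^{-n-1}}E_{n+1}$. The classes $x_n=Tu_n+v_n$ have the required properties. $\square$

*Proof of Proposition 2.* (a) By (6),
$$\inf_{H|_K\ge0}c(a;H)=\inf_{b:\ \langle a,b\rangle\ne0}\big(ev\langle a,b\rangle-c_K(b)\big).$$
So $a\in D(K)$ exactly when the functional $\langle a,\cdot\rangle$ is bounded for the seminorm $\exp(-c_K)$. On a finite-dimensional space over a complete field, a functional is bounded for a seminorm exactly when it vanishes on the null space. Here the null space is $N(K)$.

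(b) Let $a\in I(L)$. After multiplying $a$ by a power of $T$, we have $a=\pi(x)$ for some $x\in V(0)$. The image of $x$ in $H(\widehat{SC^*}(L))$ is torsion. Multiplying by a further power of $T$, we may assume that this image vanishes.

We claim that $c(a;H)\ge0$ whenever $H|_K\ge0$. Replacing $H$ by $H\wedge0$, we may assume that $H\le0$ and $H|_K=0$. Let $s=\|H\|$.

The image of $x$ in the cohomology of $SC^*(L)/T^sSC^*(L)$ vanishes, since the quotient map factors through the completion. As $SC^*(L)$ is free, the long exact sequence for multiplication by $T^s$ shows that the image of $x$ in $V_L$ is divisible by $T^s$. By (8), there are a function $F\ge0$ vanishing on $L$ and a class $w\in V(F)$ such that
$$\kappa(x)=T^sw\quad\text{in }V(F).$$

By (F2), $T^sw$ is the continuation of $\sigma_{-s}(w)\in V(F-s)$. Since $F-s\le F+H\le F$, it is also the continuation of a class $y\in V(F+H)$.

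Because $K\cup L=M$, at each point either $F$ or $H$ vanishes. Hence
$$0\vee(F+H)=F,\qquad0\wedge(F+H)=H.$$
Apply Lemma 3 to the commuting functions $0$ and $F+H$, with the classes $x$ and $y$. It gives $c(a;H)\ge0$.

(c) Let $a\in D(K)$. After rescaling $a$, we have $c(a;H)>0$ whenever $H|_K\ge0$. Choose a smooth $\rho:M\to[0,1]$ equal to $0$ on $K$ and $1$ on $L$. Choose non-degenerate Hamiltonians $G_n$, $n\geq0$, with
$$-(n+1)\rho+2^{-n-1}<G_n<-(n+1)\rho+2^{-n}.$$
The sequence $G_n$ decreases, $c(a;G_n)>0$, and $G_n+n$ is negative on $L$.

Let $x_n\in HF^*(G_n)$ be given by Lemma 7. Let $z_n\in V_L$ be the image of $\sigma_n(x_n)\in HF^*(G_n+n)$. By (F2), the class $\sigma_n(x_{n+1})\in HF^*(G_{n+1}+n)$ continues to both
$$\sigma_n(x_n)\in HF^*(G_n+n)\qquad\text{and}\qquad T\sigma_{n+1}(x_{n+1})\in HF^*(G_{n+1}+n+1).$$
Therefore $z_n=Tz_{n+1}$ in $V_L$.

Choose cocycles $\tilde z_n\in SC^*(L)$ representing $z_n$, and cochains $w_n\in SC^*(L)$ with $\tilde z_n-T\tilde z_{n+1}=\partial w_n$. The series $\sum_nT^nw_n$ converges in $\widehat{SC^*}(L)$, and
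$$\hat\partial\Big(\sum_{n\ge0}T^nw_n\Big)=\tilde z_0.$$
Since $\pi(z_0)=Ta$, we conclude that $r_L(a)=0$. $\square$

### 5.2 Heavy and superheavy sets

*Proof of Theorem 2.* Choose a compact neighborhood $K_0$ of $K$ for which $\dim D(K_0)$ is minimal. Then $D(K')=D(K_0)$ for every compact neighborhood $K'\subset K_0$ of $K$.

The compact set $L=M\setminus\operatorname{int}K_0$ misses $K$, and $K_0\cup L=M$. By Proposition 2(b),
$$\tau(K)\subset I(L)\subset D(K_0).$$
Conversely, let $L$ be any compact set disjoint from $K$. Choose a compact neighborhood $K'\subset K_0$ of $K$ that misses $L$. By Proposition 2(c), $D(K_0)=D(K')\subset I(L)$. Hence $D(K_0)\subset\tau(K)$.

With Proposition 2(a), we obtain
$$\tau(K)=D(K')=N(K')^\perp\tag{12}$$
for every compact neighborhood $K'\subset K_0$ of $K$. The theorem follows because $\overline{SH^*}(K')=Q/N(K')$. $\square$

*Proof of Theorem 3.* (a) By Lemma 2(a), $K$ is $e$-heavy exactly when $e\notin N(K')$ for all small compact neighborhoods $K'$. By (12), $N(K')=\tau(K)^\perp$. This is an ideal, so it contains $e$ exactly when $\langle\tau(K),eQ\rangle=0$, that is, when $e\cdot\tau(K)=0$. Thus (a1) and (a2) are equivalent.

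A bump function equal to $1$ on $K$ shows that (a1) implies (a3). If $\zeta_e(H)>0$, then $c(e;-nH)\to-\infty$, so (a3) implies (a4).

Suppose now that $K$ is not $e$-heavy. By Lemma 2(a), it has a compact neighborhood $L$ that is not $e$-heavy. By (SH3) and Proposition 2(b),
$$e\in I(L)\subset D\big(\overline{M\setminus L}\big).$$
So there is $C$ with $c(e;H)\ge-C$ for all functions $H$ supported in $L$. For these functions, (5) also gives
$$c(e;H)\le c(e;0)-c(e;-H)\le c(e;0)+C.$$
A time-dependent Hamiltonian supported in $L$ lies between $\min_tH_t$ and $\max_tH_t$, so it obeys the same bounds. Thus (a4) fails.

(c) The definitions give $\min_XH\le\zeta_e(H)$ for $e$-heavy $X$, and $\zeta_e(H)\le\max_XH$ for $e$-superheavy $X$. Apply Theorem 1 to $\Phi=H$. It gives $\zeta_e(H)=\max\Sigma_e(H)$. Hence $\{H=\zeta_e(H)\}$ is $e$-heavy and $\{H\le\zeta_e(H)\}$ is $e$-superheavy. These two sets attain the bounds.

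(b) Conditions (b2) and (b3) are equivalent by (SH3). If $K$ misses an $e$-heavy set, a function equal to $0$ on $K$ and $1$ on that set shows that $K$ is not $e$-superheavy. Conversely, suppose that $K$ meets every $e$-heavy set. For each $H$, it then meets $\{H=\zeta_e(H)\}$, so $\zeta_e(H)\le\max_KH$. $\square$

### 5.3 Energy shells

We prove Theorem 4(b) for all involutive maps at once.

**Proposition 3.** *Let $\Phi:M\to B$ be involutive, and let $P\subset B$ be a closed set whose boundary misses $\Sigma_1(\Phi)$. Put $K=\Phi^{-1}(P)$, and let $Q_P$ be the sum of the factors $e_iQ$ with $\Sigma_{e_i}(\Phi)\subset P$. Then restriction induces isomorphisms of algebras*
$$Q_P\simeq SH^*(K)\simeq\widehat{SH^*}(K)\simeq\overline{SH^*}(K).$$

*Proof.* Let $L=\Phi^{-1}(\overline{B\setminus P})$. By Theorem 1, $K\cap L$ is not heavy. By (SH1) and (SH3), $SH^*(K\cap L)=0$. Then (SH2) gives $Q\simeq SH^*(K)\oplus SH^*(L)$. Hence $r_K$ is surjective and $Q=I(K)\oplus I(L)$.

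Each $\Sigma_{e_i}(\Phi)$ is connected and misses $\partial P$. It therefore lies either in the interior of $P$ or in $B\setminus P$. In the first case $L$ is not $e_i$-heavy, so $e_iQ\subset I(L)$. In the second case $e_iQ\subset I(K)$. Distinct factors $e_iQ$ are orthogonal, so
$$I(L)=Q_P,\qquad I(K)=Q_P^\perp.$$
Thus $r_K$ maps $Q_P$ isomorphically onto $SH^*(K)$.

By Proposition 2, $Q_P=I(L)\subset N(K)^\perp$, so $N(K)\subset Q_P^\perp=I(K)$. By Lemma 1, $N(K)=I(K)$. Since $r_K$ is surjective, all three theories equal $Q/I(K)$. $\square$

*Proof of Theorem 4.* View $H$ as an involutive map to a compact interval containing $H(M)$, $s$ and $s'$ in its interior. By Theorem 1, $\Sigma_{e_i}(H)$ is a compact interval. Applying (2) to $f=\pm\mathrm{id}$ shows that $\Sigma_{e_i}(H)=\mathcal B_i$.

(a) The shell $M_{s,s'}$ is heavy exactly when $[s,s']$ meets a band. If it is heavy, then $1\notin N(M_{s,s'})$, and all three theories are non-zero by Lemma 1. Otherwise $SH^*(M_{s,s'})=0$ by (SH1) and (SH3), and the other two theories vanish with it.

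(b) This is Proposition 3 with $P=[s,s']$.

(c) Suppose that $[s,s']$ lies in the interior of $\mathcal B_i=[b_-,b_+]$. Put
$$K=\{H\le s'\},\qquad L=\{H\ge s\},\qquad X_\pm=H^{-1}(b_\pm).$$
Then $K\cup L=M$ and $K\cap L=M_{s,s'}$. Both $X_+$ and $X_-$ are $e_i$-heavy. By Lemma 2(b) and Proposition 2(a),
$$D(X_+)\cap D(X_-)=\big(N(X_+)+N(X_-)\big)^\perp\ne0.$$
Since $X_+$ misses $K$ and $X_-$ misses $L$, Proposition 2(c) gives $I(K)\cap I(L)\ne0$. The connecting map $\delta:SH^*(M_{s,s'})\to Q$ in (SH2) is therefore non-zero.

The map $\delta$ is defined over $\Lambda_0$. It therefore sends classes with representatives of arbitrarily small norm into $N(M)$. We have $N(M)=0$, because $c_M(a)=c(a;0)$ is finite for $a\neq0$. So $\delta$ descends to a non-zero map on $\widehat{SH^*}(M_{s,s'})$.

By exactness, $\delta$ vanishes on the image of $Q$. By Lemma 1, that image is $\overline{SH^*}(M_{s,s'})$, which is therefore a proper subspace. $\square$

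**Example 1)** Suppose that $c_1(M)$ or $[\omega]$ vanishes on $\pi_2(M)$. Then $Q$ is non-negatively graded and one-dimensional in degree zero, so it is local. Every Hamiltonian has a single band. By Corollary 1, every integrable system on $M$ has either one superheavy fiber or an uncountable connected family of heavy fibers. No assumption on its singularities is needed.

**Example 2)** Let $M=T^n_p\times T^n_q$ with the form $dp\wedge dq$, and let $H$ be a non-constant function of $p$. The tori $\{p\}\times T^n$ are heavy [9], so the band is $[\min H,\max H]$. By Theorem 4(c), the reduced and completed theories differ on every shell with $\min H<s\le s'<\max H$.
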